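\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\newcommand{\BC}{{\mathbb C}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\vol}{vol}

\title[Periodic billiard trajectories on the sphere]{An application of valued differential fields to Ivrii's conjecture on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ivrii conjectured that the periodic billiard trajectories of a smooth Euclidean domain have measure zero. On the unit sphere this is false, as a hemisphere or an octant shows. We determine the lengths at which it can fail: in any dimension, for any smooth boundary and any number of reflections, the periodic trajectories whose length is not a multiple of $\pi$ have measure zero. The proof constructs a valuation on a field of Taylor series along which all segments of a trajectory become isotropic. It follows that every smooth spherical domain satisfies Weyl's two-term formula up to a sharp error proportional to its volume. In a strictly increasing family of domains containing no great circle, all but countably many satisfy the two-term formula itself.
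\end{abstract}

\maketitle

\section{Introduction}

The distribution of the large eigenvalues of the Laplacian on a compact Riemannian manifold $\Omega$ with smooth boundary depends on how many billiard trajectories in $\Omega$ are periodic (see \cite{SV} for an introduction). Let $d=\dim\Omega$, let $N(\lambda)$ be the number of eigenvalues not exceeding $\lambda^2$, and put
$$c_0=\frac{b_d\vol(\Omega)}{(2\pi)^d},\qquad c_1=\frac{b_{d-1}\vol(\partial\Omega)}{4(2\pi)^{d-1}},$$
where $b_j$ is the volume of the unit ball in $\BR^j$. Ivrii \cite{Iv} proved Weyl's two-term formula
\begin{equation}\label{e.Weyl}
N(\lambda)=c_0\lambda^d\mp c_1\lambda^{d-1}+o(\lambda^{d-1})
\end{equation}
under the assumption that the periodic trajectories have Liouville measure zero. Here and below, the upper sign refers to the Dirichlet problem and the lower sign to the Neumann problem. He proposed the following.

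\begin{conjecture}\label{c.Ivrii}
The periodic billiard trajectories in a bounded smooth domain of $\BR^d$ have measure zero.
\end{conjecture}

Our subject is the corresponding problem in curvature $1$. We use the following terminology.

\begin{definition}\label{d.table}
A {\em spherical table} is a Riemannian manifold $\Omega$ of dimension $d\geq2$ and constant curvature $1$, with $C^\infty$ boundary. It need not be compact, so a piecewise smooth domain in $S^d$ becomes a spherical table once its corners are deleted. A {\em trajectory} is a unit speed geodesic which is reflected at $\partial\Omega$ by the usual law, and which meets $\partial\Omega$ transversally and finitely often in finite time. We denote by
\begin{itemize}
\item[(i)] $P$ the symplectic manifold of unit vectors at $\partial\Omega$ pointing strictly inward, identified with the open unit ball bundle in $T^*\partial\Omega$;
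\item[(ii)] $P_k\subset P$ the open subset where the $k$-th iterate $T^k$ of the billiard map is defined; and
\item[(iii)] $L_k:P_k\to\BR$ the total length of the first $k$ segments.
\end{itemize}
\end{definition}

The statement of Conjecture \ref{c.Ivrii} fails for spherical tables. In a hemisphere, each trajectory closes after length $2\pi$. In the orthant $\{x\in S^d,\ x^0,\dots,x^d\geq0\}$, the trajectories are the curves $(|\gamma^0(t)|,\dots,|\gamma^d(t)|)$ for great circles $\gamma$, so they close after length $\pi$. An open set of these survives when the corners are rounded off. The natural substitute for Conjecture \ref{c.Ivrii} is therefore the following.

\begin{question}\label{q.main}
On a spherical table, do the periodic trajectories whose length is not a multiple of $\pi$ have measure zero?
\end{question}

In the Euclidean case, period three was settled by Rychlik \cite{Ry} in the plane and by Vorobets \cite{Vo} in all dimensions, with other proofs in \cite{St}, \cite{Wo} and \cite{BZ}. Period four in the plane was settled by Glutsyuk and Kudryashov \cite{GK}, and generic domains were treated by Petkov and Stojanov \cite{PS}. The work closest to ours is that of Blumen, Kim, Nance and Zharnitsky \cite{BKNZ}, who answered Question \ref{q.main} for period three on $S^2$. They showed that a set of positive measure can occur only for the perimeters $\pi$, $3\pi$ and $5\pi$ (see also \cite{Fi} for projective billiards). We know of no earlier answer for a larger period.

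One reason why the period has been restricted is the following. A set of periodic trajectories of positive measure gives a formal solution of an overdetermined differential system, whose unknowns are the $k$ pieces of the boundary (\cite{BZ}, \cite{GK}). For small $k$, one can find an obstruction in the jets of low order. No fixed order can be expected to suffice for all $k$; compare the Euclidean examples of Callis \cite{Ca}.

\medskip
In this paper, we treat the formal solution as a whole, by means of valued differential fields, and answer Question \ref{q.main} affirmatively.

\begin{theorem}\label{t.main}
Let $\Omega$ be a spherical table. Outside a set of unit tangent vectors of Liouville measure zero, the following hold.
\begin{itemize}
\item[(i)] The length of every closed trajectory belongs to $\pi\BZ$.
\item[(ii)] If $\Omega$ is a domain in $S^2$, the length of every closed trajectory with $k$ reflections belongs to $k\pi+2\pi\BZ$.
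\end{itemize}
\end{theorem}

The orthant shows that $\pi\BZ$ cannot be replaced by a smaller set in (i). For $k=3$, part (ii) gives the odd multiples of $\pi$ found in \cite{BKNZ}. We deduce Theorem \ref{t.main} from a pointwise statement, in which the trajectory is not required to close.

\begin{theorem}\label{t.flat}
Let $\Omega$ be a spherical table and let $z\in P_k$. If ${\rm d}L_k$ vanishes to infinite order at $z$, then $L_k(z)\in\pi\BZ$.
\end{theorem}

The idea of the proof is to let the trajectory degenerate in the complexified sphere. Two points joined by an isotropic line have distance zero, and a reflection sends isotropic lines to isotropic lines. A constant total length could thus be evaluated by continuing the trajectory analytically until its first segment becomes isotropic. Isotropic degenerations were used by Glutsyuk (\cite{Gl1}, \cite{Gl2}) for complex planar billiards. In our situation no continuation is available, because the boundary is known only through Taylor series which may diverge. We replace it by a valuation on a field of such series, constructed one reflection at a time. The jets of the next piece of the boundary are first integrals of a Lagrangian foliation. This makes them linearly disjoint from the field already constructed, over a subfield on which the valuation turns out to be trivial.

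Theorem \ref{t.main} has consequences for the spectrum. Together with a theorem of Safarov \cite{Sa}, it bounds the possible failure of (\ref{e.Weyl}) by a quantity that does not involve the shape of the boundary.

\begin{theorem}\label{t.Weyl}
For every compact spherical table,
$$\limsup_{\lambda\to\infty}\ \lambda^{1-d}\,\bigl|N(\lambda)-c_0\lambda^d\pm c_1\lambda^{d-1}\bigr|\ \leq\ d\,c_0.$$
In particular, if $c_1>d\,c_0$, then for all large $\lambda$ we have P\'olya's inequalities: $N(\lambda)<c_0\lambda^d$ for the Dirichlet problem and $N(\lambda)>c_0\lambda^d$ for the Neumann problem. This applies to every smooth domain in $S^2$ of area less than $4\pi/5$.
\end{theorem}

The constant $d\,c_0$ is attained by the real projective space. P\'olya's inequalities for special spherical domains were studied by B\'erard and Besson \cite{BB}. The next result shows that the tables violating (\ref{e.Weyl}) are rare.

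\begin{theorem}\label{t.family}
Let $f$ be a smooth function on $S^d$ and let $I$ be an open interval of regular values of $f$. Assume that none of the domains $\Omega_t=\{f\leq t\}$, $t\in I$, contains a great circle. Then for all but countably many $t\in I$, the periodic trajectories of $\Omega_t$ have measure zero and $\Omega_t$ satisfies (\ref{e.Weyl}).
\end{theorem}

We do not classify the tables that have a positive measure of closed trajectories with length in $\pi\BZ$. Nor does our argument prove Conjecture \ref{c.Ivrii}. It uses the fact that spherical distance is the logarithm of an algebraic function of the two endpoints, up to a constant factor.

Section 2 collects the facts on valuations and derivations that we need. Section 3 contains the construction of the valuation and the proofs of the theorems.

\section{Review of valued fields with derivations}

The results of this section are of a standard kind (see Chapter 6 of \cite{ADH} and Section II.1 of \cite{Ko}). We include proofs, since our derivations may take values in a larger field. All fields contain $\BC$ and all derivations are $\BC$-linear.

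\subsection{}
A {\em degree} on a field $E$ is a map $\deg:E\to\BQ\cup\{-\infty\}$ such that $-\deg$ is a valuation trivial on $\BC$. Thus $\deg f=-\infty$ only for $f=0$, and
$$\deg(fg)=\deg f+\deg g,\qquad \deg(f+g)\leq\max(\deg f,\deg g).$$
It is {\em trivial} on a subfield if all nonzero elements of the subfield have degree $0$. We write $\sO_E=\{\deg\leq0\}$ and ${\bf m}_E=\{\deg<0\}$. The {\em residue} of an element of $\sO_E$ is its class modulo ${\bf m}_E$. The degree of a vector is the largest degree of its components. A degree extends to any algebraic extension of $E$.

\begin{definition}\label{d.Euler}
Let $B$ be a subfield of a field $E$ with a degree. A derivation $X:B\to E$ is
\begin{itemize}
\item[(i)] {\em bounded on $B$} if $\deg Xf\leq\deg f$ for all $f\in B$; and
\item[(ii)] {\em Euler on $B$} if $\deg\bigl(Xf-(\deg f)f\bigr)<\deg f$ for all nonzero $f\in B$.
\end{itemize}
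\end{definition}

An Euler derivation is bounded, and it remains Euler if we add bounded derivations multiplied by elements of ${\bf m}_E$. Each of the two inequalities passes from $f$ and $g$ to $fg$ and $f/g$. So it suffices to check them on a subring with fraction field $B$. Note that
\begin{equation}\label{e.kernel}
\mbox{if $X$ is Euler, $f\neq0$ and $Xf=0$, then } \deg f=0.
\end{equation}

\begin{lemma}\label{l.algebraic}
Let $B\subset A$ be subfields of a field $E$ with a degree, where $A$ is algebraic over $B$. If a derivation $X:A\to E$ is bounded (resp. Euler) on $B$, then it is bounded (resp. Euler) on $A$.
\end{lemma}

\begin{proof}
Derivations extend uniquely to algebraic extensions, so we may assume that $E$ is algebraically closed and $A$ is the algebraic closure of $B$.

Let $B^{\rm sh}\subset A$ be the strict henselization of $B$. Its valuation ring is a union of localizations of rings $\sO_B[t]$, where $t$ is a root of a monic polynomial $\varphi$ over $\sO_B$ and $\varphi'(t)$ is a unit. We have $Xt=-\varphi^X(t)/\varphi'(t)$, where $\varphi^X$ is obtained by applying $X$ to the coefficients. As $X$ maps $\sO_B$ into $\sO_E$ (resp. ${\bf m}_E$), it does the same to the valuation ring of $B^{\rm sh}$. Every nonzero element of $B^{\rm sh}$ is a unit of this ring times an element of $B$. Hence $X$ is bounded (resp. Euler) on $B^{\rm sh}$.

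Since the residue characteristic is zero, $A$ is obtained from $B^{\rm sh}$ by a transfinite succession of extensions $C\subset C(t)$ of the following form: $t^e\in C$ for a prime $e$, and $\deg t$ is not the degree of an element of $C$ (Chapter 5 of \cite{EP}). Suppose that the required inequality holds on $C$. It holds for $t$, because $e\,Xt/t=X(t^e)/t^e$. The nonzero terms of $\sum_{j=0}^{e-1}a_jt^j$, $a_j\in C$, satisfy the inequality and have distinct degrees. Thus the sum satisfies it, too.
\end{proof}

\subsection{}
The next two lemmas allow us to adjoin the constants of a family of derivations without changing the degrees already assigned.

\begin{lemma}\label{l.disjoint}
Let $A$ be a subfield of a field $F$, preserved by a family of derivations of $F$. Let $K\subset F$ be the field of common constants of the family. Then $A$ and $K$ are linearly disjoint over $A\cap K$.
\end{lemma}

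\begin{proof}
Otherwise, take a shortest relation $h_1+a_2h_2+\cdots+a_rh_r=0$ with $a_j\in A$ among elements $h_j\in K$ that are linearly independent over $A\cap K$. A derivation in the family turns it into a shorter relation, so it annihilates each $a_j$. Then $a_j\in A\cap K$, a contradiction.
\end{proof}

\begin{lemma}\label{l.tensor}
Let $A,K\subset F$ be linearly disjoint over $C=A\cap K$, with $C$ algebraically closed in $K$. A degree on $A$ which is trivial on $C$ extends to a degree on the compositum $AK$ such that
\begin{equation}\label{e.tensor}
\deg\sum_j a_jh_j=\max_j\deg a_j
\end{equation}
whenever $a_j\in A$ and the $h_j\in K$ are linearly independent over $C$. This degree is trivial on $K$. A derivation of $AK$ which is bounded (resp. Euler) on both $A$ and $K$ is bounded (resp. Euler) on $AK$.
\end{lemma}

\begin{proof}
Since the degree is trivial on $C$, formula (\ref{e.tensor}) gives a well-defined function on $A\otimes_CK$ satisfying the ultrametric inequality. To see that it is additive on products, we may multiply the two factors by elements of $A$ and assume that both have degree $0$. They then have nonzero images in $(\sO_A/{\bf m}_A)\otimes_CK$. This ring is a domain, because $K$ is a regular extension of $C$. So the product has degree $0$, and the function extends to the fraction field $AK$. The last assertion follows by differentiating the sum in (\ref{e.tensor}) term by term.
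\end{proof}

\section{Proofs of Theorems \ref{t.main} -- \ref{t.family}}

Fix a spherical table $\Omega$ and a point $z\in P_k$, and put $m=d-1$. Develop $\Omega$ isometrically into $S^d\subset\BR^{d+1}$ along the trajectory of $z$. For the trajectory of a nearby point of $P_k$, let $x_0,\dots,x_k\in S^d$ be the successive boundary points, $n_i$ a unit normal to the boundary at $x_i$, and $q_i$ and $p_i$ the incoming and outgoing velocities at $x_i$. Let $l_i$ be the length of the segment from $x_i$ to $x_{i+1}$, and put $u_i=\exp(\sqrt{-1}\,l_i)$. These are smooth functions near $z$. They satisfy
\begin{equation}\label{e.motion}
\begin{gathered}
x_{i+1}=x_i\cos l_i+p_i\sin l_i,\qquad q_{i+1}=-x_i\sin l_i+p_i\cos l_i,\\
p_{i+1}=q_{i+1}-2\la n_{i+1},q_{i+1}\ra n_{i+1},\qquad \la n_i,{\rm d}x_i\ra=0,\qquad \la n_i,p_i\ra\neq0.
\end{gathered}
\end{equation}

Choose coordinates $s_1,\dots,s_m$ on $\partial\Omega$ near the base point of $z$, and let $\eta_1,\dots,\eta_m$ be the dual coordinates on the cotangent spaces. Let $F$ be the fraction field of the ring of complex formal power series at $z$ in these $2m$ coordinates. From now on, we replace every function by its Taylor series, and we extend $\la\cdot,\cdot\ra$ bilinearly to $F^{d+1}$. Note that $\cos l_i$ and $\sin l_i$ lie in $\BC(u_i)$ and that ${\rm d}l_i={\rm d}u_i/(\sqrt{-1}\,u_i)$.

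A {\em vector field} means an $F$-linear combination of the derivations
$$\delta_j=\frac{\partial}{\partial s_j},\qquad \delta_{m+j}=\eta_1\frac{\partial}{\partial\eta_j}\qquad(1\leq j\leq m).$$
A vector field or a differential form is {\em over} a subfield $B\subset F$ if its components with respect to $\delta_1,\dots,\delta_{2m}$ lie in $B$. When $B$ has a degree, the degree of such an object is the largest degree of these components.

Put $\theta_i=\la p_i,{\rm d}x_i\ra$ and $\alpha_i=\cos l_i\,{\rm d}x_i+\sin l_i\,{\rm d}p_i$. Since $x_i$ and $p_i$ are orthonormal, (\ref{e.motion}) gives
\begin{equation}\label{e.variation}
{\rm d}x_{i+1}=\alpha_i+q_{i+1}\,{\rm d}l_i,\qquad \la q_{i+1},\alpha_i\ra=\theta_i,\qquad \theta_{i+1}=\theta_i+{\rm d}l_i.
\end{equation}
Thus $\omega={\rm d}\theta_i=\sum_j{\rm d}\eta_j\wedge{\rm d}s_j$ does not depend on $i$. Its matrix in the basis $\delta_a$ is $\eta_1$ times the standard symplectic matrix. The vector field $Z=\sum_j\eta_j\,\partial/\partial\eta_j$ satisfies $\iota_Z\omega=\theta_0$.

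\begin{definition}\label{d.K}
Let $\sV_i$ be the space of vector fields $X$ with $Xx_i=0$, and let $K_i\subset F$ be the field of their common constants.
\end{definition}

\begin{lemma}\label{l.K}
The space $\sV_i$ is Lagrangian for $\omega$. The field $K_i$ contains the components of $x_i$ and $n_i$. For $h\in K_i$, the form ${\rm d}h$ is a $K_i$-linear combination of the components of ${\rm d}x_i$.
\end{lemma}

\begin{proof}
The values of ${\rm d}x_i$ are orthogonal to $x_i$ and $n_i$, so $\dim\sV_i\geq m$. As $\omega=\la{\rm d}p_i\wedge{\rm d}x_i\ra$ vanishes on $\sV_i$, this space is Lagrangian. The normal $n_i$ is a smooth function of $x_i$, which gives the second assertion. Choose components $y_1,\dots,y_m$ of $x_i$ with independent differentials. For $h\in K_i$, we can write ${\rm d}h=\sum h_j\,{\rm d}y_j$ with $h_j\in F$. Contracting $\sum{\rm d}h_j\wedge{\rm d}y_j=0$ with $X\in\sV_i$, we get $Xh_j=0$.
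\end{proof}

The following definition expresses that the $i$-th boundary point stays in general position while the velocity tends to infinity in a direction transversal to the boundary.

\begin{definition}\label{d.adapted}
A subfield $B\subset F$ with a degree is {\em adapted to the $i$-th reflection} if
\begin{itemize}
\item[(1)] $B$ contains $\eta_1,\dots,\eta_m$, $u_0,\dots,u_{i-1}$, the components of $p_i$ and the field $K_i$, and $\deg\eta_1=1$;
\item[(2)] each $\delta_a$ preserves $B$ and is bounded on $B$, and $Z$ is Euler on $B$;
\item[(3)] the degree is trivial on $K_i$; and
\item[(4)] $\deg p_i=\deg\la n_i,p_i\ra=1$.
\end{itemize}
\end{definition}

\begin{lemma}\label{l.start}
There is a field adapted to the $0$-th reflection.
\end{lemma}

\begin{proof}
The field $K_0$ consists of the constants of the $\partial/\partial\eta_j$. So it is preserved by the $\partial/\partial s_j$, and the $\eta_j$ are algebraically independent over it. Give $K_0(\eta_1,\dots,\eta_m)$ the total degree in $\eta$. Then the $\delta_a$ are bounded and $Z$ is Euler. If $(g^{jr})$ is the inverse metric of the boundary and $c=\la n_0,p_0\ra$, then
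$$p_0=\sum_{j,r} g^{jr}\eta_j\frac{\partial x_0}{\partial s_r}+c\,n_0,\qquad c^2=1-\sum_{j,r} g^{jr}\eta_j\eta_r.$$
Extend the degree to $K_0(\eta_1,\dots,\eta_m,c)$. Then $\deg c=1$, which gives (4), and (2) holds by Lemma \ref{l.algebraic}.
\end{proof}

\begin{proposition}\label{p.step}
Let $B$ be adapted to the $i$-th reflection, $i<k$. Then there are a field $B\subset B'\subset F$ and an extension of the degree to $B'$ such that $B'$ is adapted to the $(i+1)$-th reflection and $\deg\sin l_i\leq-1$.
\end{proposition}

\begin{proof}
Write $l,u,\alpha$ for $l_i,u_i,\alpha_i$, and write $x,q,n,\sV,K$ for the objects with index $i+1$. By Definition \ref{d.adapted} and (\ref{e.variation}),
\begin{equation}\label{e.known}
\deg x_i=\deg n_i=0,\quad \deg{\rm d}x_i\leq0,\quad \deg{\rm d}p_i\leq1,\quad \deg(\theta_i-\theta_0)\leq0.
\end{equation}
The last inequality holds because $\theta_i-\theta_0$ is a constant multiple of the logarithmic differential of $u_0\cdots u_{i-1}\in B$. Fix an index $\nu$ such that the component $p_i^\nu$ has degree $1$.

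We record two facts valid for any extension of the degree to a subfield of $F$ containing $B(u)$. First, a vector field $X$ over this subfield satisfies
\begin{equation}\label{e.dual}
\deg\iota_X\omega=\deg X+1.
\end{equation}
Second, if $\deg x^\nu\leq0$, then
\begin{equation}\label{e.small}
\deg\sin l\leq-1,\quad \deg\cos l=0,\quad \deg\alpha\leq0,\quad \deg q=\deg q^\nu=1.
\end{equation}
Indeed, $\deg\cos l\leq\max(0,\deg\sin l)$. If we had $\deg\sin l>-1$, the second term of $x^\nu=x_i^\nu\cos l+p_i^\nu\sin l$ would have positive degree, larger than that of the first term. This proves the first assertion of (\ref{e.small}), and the others follow from it.

\medskip
{\em Step 1: linear disjointness.}
Let $A$ be the algebraic closure of $B(u)$ in $F$. It contains the components of $x$ and $q$. We claim that
\begin{equation}\label{e.V}
\sV=\{X,\ \alpha(X)=\theta_i(X)\,q\}.
\end{equation}
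If $Xx=0$, then (\ref{e.variation}) gives $\alpha(X)=-(Xl)q$ and $Xl=-\theta_i(X)$. Conversely, if $\alpha(X)$ is a multiple of $q$, then so is $Xx$. As $\la n,Xx\ra=0$ and $\la n,q\ra\neq0$, we get $Xx=0$.

By (\ref{e.V}), the space $\sV$ has a basis over $A$. An element $X\in\sV$ over $A$ maps $B$ into $A$ and satisfies $Xu=-\sqrt{-1}\,u\,\theta_i(X)\in A$. Hence it preserves $A$. By Lemma \ref{l.disjoint}, the fields $A$ and $K$ are linearly disjoint over $C=A\cap K$. Since $A$ is algebraically closed in $F$, the field $C$ is algebraically closed in $K$.

\medskip
{\em Step 2: the degree on $A$.}
We extend the degree to $A$ in such a way that
\begin{itemize}
\item[(a)] every $X\in\sV$ over $A$ with $\deg X\leq0$ is bounded on $A$; and
\item[(b)] there is $Z^*\in\sV$ over $A$ which is Euler on $A$, with $\deg(Z^*-Z)\leq-1$.
\end{itemize}
To obtain $Z^*$, we will find a $1$-form $\theta^*$ over $A$ which vanishes on $\sV$ and satisfies $\deg(\theta^*-\theta_0)\leq0$. Define $Z^*$ by $\iota_{Z^*}\omega=\theta^*$. Then $Z^*\in\sV$ because $\sV$ is Lagrangian, and $\deg(Z^*-Z)\leq-1$ by (\ref{e.dual}). In particular, $Z^*$ is Euler on $B$.

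Suppose that $u$ is algebraic over $B$. Take any extension of the degree to $A$. The $\delta_a$ preserve $A$ and are bounded on it by Lemma \ref{l.algebraic}. This gives (a), and also $\deg{\rm d}l=\deg({\rm d}u/u)\leq0$. So we can take $\theta^*=\theta_{i+1}=\theta_i+{\rm d}l$, and $Z^*$ is Euler on $A$ by Lemma \ref{l.algebraic}.

Suppose that $u$ is transcendental over $B$. Then $x^\nu$ is a nonconstant rational function of $u$ over $B$. Thus $x^\nu$ is transcendental over $B$ and $A$ is algebraic over $B(x^\nu)$. Define
\begin{equation}\label{e.Gauss}
\deg\sum_ja_j(x^\nu)^j=\max_j\deg a_j\qquad(a_j\in B)
\end{equation}
and extend this degree to $A$. As $\deg x^\nu=0$, we have (\ref{e.small}). By (\ref{e.V}), we can take $\theta^*=\theta_i-\alpha^\nu/q^\nu$. The vector fields in (a) are bounded on $B$, the field $Z^*$ is Euler on $B$, and all of them annihilate $x^\nu$. They have the same properties on $B(x^\nu)$ by (\ref{e.Gauss}), and on $A$ by Lemma \ref{l.algebraic}.

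\medskip
{\em Step 3: the degree on $B'$.}
As $Z^*$ annihilates $C$, the degree is trivial on $C$ by (\ref{e.kernel}). Put $B'=AK$, with the degree of Lemma \ref{l.tensor}. It is trivial on $K$. So $\deg x=\deg n=0$, and (\ref{e.small}) holds in both cases of Step 2.

By Lemma \ref{l.tensor}, the vector fields in (a) are bounded on $B'$ and $Z^*$ is Euler on $B'$. Write a basis of $\sV$ over $A$ as an $m\times2m$ matrix, and multiply it by the inverse of an $m\times m$ submatrix whose determinant has maximal degree. The new basis $X_1,\dots,X_m$ has entries of degree $\leq0$ and contains the identity matrix. Hence $\deg\sum a_jX_j=\max\deg a_j$ for $a_j\in B'$, and therefore
\begin{equation}\label{e.bound}
\deg Xh\leq\deg X+\deg h\quad\mbox{for $h\in B'$ and $X\in\sV$ over $B'$.}
\end{equation}

\medskip
{\em Step 4: transversality.}
Put $c=\la n,q\ra$, so that $\deg c\leq1$. We show that $\deg c=1$.

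Let $X\in\sV$ be over $B'$. From $x_i=x\cos l-q\sin l$ and $p_i=x\sin l+q\cos l$, we obtain
$$Xx_i=-(Xl)\,p_i-(\sin l)\,Xq,\qquad Xp_i=(Xl)\,x_i+(\cos l)\,Xq.$$
Pair the first equation with $n_i$. As $\deg\la n_i,p_i\ra=1$, we get $\deg Xl\leq\deg Xq-2$. It follows that $\deg Xx_i\leq\deg Xq-1$ and $\deg Xp_i\leq\deg Xq$. Now
$$\iota_X\omega=\la Xp_i,{\rm d}x_i\ra-\la Xx_i,{\rm d}p_i\ra,$$
so (\ref{e.known}) and (\ref{e.dual}) give
\begin{equation}\label{e.injective}
\deg X\leq\deg Xq-1.
\end{equation}
In particular, $X\mapsto Xq$ is injective. By counting dimensions, its image is the whole orthogonal complement of $x$ and $q$ in $(B')^{d+1}$.

Let $e_\nu$ be the $\nu$-th coordinate vector and put $r=(e_\nu-x^\nu x)/q^\nu$. Then $\la r,x\ra=0$, $\la r,q\ra=1$ and $\deg r\leq-1$. The vector $n-cr$ is orthogonal to $x$ and $q$ and has degree $\leq0$. So it equals $Xq$ for some $X\in\sV$ over $B'$, and $\deg X\leq-1$ by (\ref{e.injective}). Since $Xn=0$,
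$$Xc=\la n,Xq\ra=1-c\la n,r\ra.$$
If $\deg c<1$, the right-hand side has degree $0$, while the left-hand side has negative degree by (\ref{e.bound}). Thus $\deg c=1$.

\medskip
{\em Step 5: the remaining derivations.}
From $\la n,{\rm d}x\ra=0$ and (\ref{e.variation}), we have ${\rm d}l=-\la n,\alpha\ra/c$. Hence ${\rm d}l$ is over $B'$ and has degree $\leq-1$. Consequently ${\rm d}x=\alpha+q\,{\rm d}l$ is over $B'$ and has degree $\leq0$. By Lemma \ref{l.K}, each $\delta_a$ maps $K$ into $B'$ and is bounded on $K$. It also maps $B(u)$, and hence $A$, into $B'$. So it preserves $B'$.

If $u$ is algebraic over $B$, we have seen that $\delta_a$ is bounded on $A$. If $u$ is transcendental, then $\delta_a$ is bounded on $B(x^\nu)$ by (\ref{e.Gauss}) and $\deg\delta_ax^\nu\leq0$, and so it is bounded on $A$ by Lemma \ref{l.algebraic}. In both cases, $\delta_a$ is bounded on $B'$ by Lemma \ref{l.tensor}. Since $Z^*$ is Euler on $B'$ and $\deg(Z-Z^*)<0$, the field $Z$ is Euler on $B'$.

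Finally, $p_{i+1}=q-2cn$ has components in $B'$ and degree $\leq1$, while $\la n,p_{i+1}\ra=-c$ has degree $1$. This gives (4) of Definition \ref{d.adapted} and completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.flat}]
By Lemma \ref{l.start} and $k$ applications of Proposition \ref{p.step}, we obtain a field with a degree, containing all the $u_i$, in which
$$\deg(u_i-u_i^{-1})\leq-1\qquad(0\leq i<k).$$
So $\deg u_i=0$ and the residue of $u_i$ is a sign $\varepsilon_i=\pm1$. By assumption, the Taylor series of $L_k=\sum l_i$ is constant. Thus $u_0\cdots u_{k-1}$ is the complex number $\exp(\sqrt{-1}\,L_k(z))$. A complex number is its own residue, so
\begin{equation}\label{e.signs}
\exp\bigl(\sqrt{-1}\,L_k(z)\bigr)=\varepsilon_0\cdots\varepsilon_{k-1}=\pm1.
\end{equation}
This means that $L_k(z)\in\pi\BZ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Consider first the closed trajectories without reflections. Each of them develops to a great circle preserved by some element $g\in{\rm O}(d+1)$ of the holonomy group, which is countable. As $d\geq2$, the great circles preserved by $g$ form a proper algebraic subset of the Grassmannian unless $g=\pm{\rm Id}$. If $g=\pm{\rm Id}$, the length lies in $\pi\BZ$. For a domain in $S^2$, it lies in $2\pi\BZ$.

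Now let $k\geq1$. Along the trajectories issuing from $P$, the Liouville measure is the product of the symplectic volume of $P$ and the time. By Lebesgue's density theorem, it suffices to consider the trajectory of a density point $z$ of the fixed point set of $T^k$. A smooth function vanishes to infinite order at a density point of its zero set, for otherwise it would have no zeros in a small open cone with vertex at that point. Hence $T^k$ agrees with the identity to infinite order at $z$. By (\ref{e.variation}), we have ${\rm d}L_k=(T^k)^*\theta_0-\theta_0$. So Theorem \ref{t.flat} applies and proves (i).

For (ii), let $\Omega$ be a domain in $S^2$. Then $x_k=x_0$ and $p_k=p_0$ in $F^3$. We use the degree constructed in the proof of Theorem \ref{t.flat}. Let $(x,v)$ be one of the pairs $(x_i,p_i)$ or $(x_i,q_i)$, and let $\bar x$ and $\bar v$ be the residues of $x$ and $v/\eta_1$. Then $\bar x$ is a unit vector and $\bar v$ is a nonzero isotropic vector orthogonal to it. The two isotropic lines in $\bar x^\perp$ are the eigenlines of the vector product with $\bar x$. Thus
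$$\bar x\times\bar v=\sigma(x,v)\sqrt{-1}\,\bar v\quad\mbox{for a sign }\sigma(x,v).$$
By (\ref{e.motion}), we have $x_{i+1}\times q_{i+1}=x_i\times p_i$ and $\bar q_{i+1}=\varepsilon_i\bar p_i$. Hence $\sigma(x_{i+1},q_{i+1})=\varepsilon_i\,\sigma(x_i,p_i)$. The reflection along the residue of $n_{i+1}$ fixes $\bar x_{i+1}$, sends $\bar q_{i+1}$ to $\bar p_{i+1}$ and has determinant $-1$. Hence $\sigma(x_{i+1},p_{i+1})=-\sigma(x_{i+1},q_{i+1})$. Going once around the trajectory, we get $(-1)^k\varepsilon_0\cdots\varepsilon_{k-1}=1$. Together with (\ref{e.signs}), this proves (ii).
\end{proof}

For Theorem \ref{t.Weyl}, we need the following result of Safarov (\cite{Sa}; see also Section 1.7 of \cite{SV}). Denote by $\{\tau\}$ the representative in $[-\pi,\pi)$ of a real number $\tau$ modulo $2\pi$.

\begin{theorem}\label{t.Safarov}
Let $\Omega$ be a compact Riemannian manifold with smooth boundary. Let $\mu$ be the Liouville measure on its unit tangent bundle, of total mass $d\,b_d\vol(\Omega)$. Let $\Pi$ be the set of vectors with a periodic trajectory and $\ell:\Pi\to\BR$ the least period. For the Dirichlet or the Neumann problem, there are a real function $\beta$ on $\Pi$ (the phase shift) and a positive function $\epsilon=\epsilon(\lambda)$ tending to $0$ as $\lambda\to\infty$, such that
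$$Q(\lambda-\epsilon)-\epsilon\ \leq\ \frac{N(\lambda)-c_0\lambda^d\pm c_1\lambda^{d-1}}{\lambda^{d-1}}\ \leq\ Q(\lambda+\epsilon)+\epsilon,$$
where
$$Q(\lambda)=\frac1{(2\pi)^d}\int_\Pi\frac{\{\pi-\beta-\lambda\ell\}}{\ell}\,{\rm d}\mu.$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t.Weyl}]
By Theorem \ref{t.main}, we have $\ell\geq\pi$ almost everywhere on $\Pi$. So the integrand defining $Q$ has absolute value at most $1$, and $|Q|\leq d\,c_0$. Theorem \ref{t.Safarov} gives the first assertion, and the second follows.

When $d=2$, the condition $c_1>2c_0$ says that the perimeter is more than twice the area. By the isoperimetric inequality on $S^2$, a domain of area $a$ has perimeter at least $\sqrt{4\pi a-a^2}$. This exceeds $2a$ if $a<4\pi/5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.family}]
Every closed trajectory in $\Omega_t$ has at least one reflection. By Theorem \ref{t.main}, it suffices to fix $k\geq1$ and $\tau_0\in\pi\BZ$, and to show that the closed trajectories with $k$ reflections and length $\tau_0$ have positive measure for only countably many $t$.

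Let $v_0$ be the velocity of such a trajectory at an interior point of $\Omega_{t_0}$. Choose a small hypersurface $W$ through $v_0$ in the unit tangent bundle of $S^d$, transversal to the geodesic flow. For $(t,v)\in I\times W$ near $(t_0,v_0)$, the trajectory of $v$ in $\Omega_t$ returns to $W$ at a unique time $\tau(t,v)$ near $\tau_0$, at a point $R(t,v)$. Let $\vartheta$ be the Liouville form, and take the normals $n_j$ to point outward. The first variation formula gives
$$\frac{\partial\tau}{\partial t}-\vartheta\Bigl(\frac{\partial R}{\partial t}\Bigr)=\sum_{j=1}^k\frac{2\la n_j,q_j\ra}{|\nabla f(x_j)|}>0.$$
Hence one of the coordinates of $(R,\tau)$ is strictly monotone in $t$ on a product neighborhood $I'\times W'$ of $(t_0,v_0)$. It follows that the sets
$$W_t=\{v\in W',\ R(t,v)=v,\ \tau(t,v)=\tau_0\},\qquad t\in I',$$
are pairwise disjoint. So only countably many of them have positive measure in $W'$.

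The pairs $(t_0,v_0)$ under consideration are covered by countably many products of such an interval $I'$ with a flow box over such a $W'$. This proves the assertion on periodic trajectories. Formula (\ref{e.Weyl}) then follows from Ivrii's theorem \cite{Iv}.
\end{proof}

\end{document}
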